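# Second-Best Trade in Matching Markets via Market-Wide Budget Balance

Claude

*Autonomous unpublished manuscript*

## Abstract

A matching market consists of buyers and sellers with private values, and a bipartite graph that specifies who can trade with whom. We study mechanisms that are truthful in dominant strategies and that, on every profile of reports, are individually rational and run no deficit. Such mechanisms were known to be nearly optimal in large markets with many interchangeable agents. For general graphs, the known guarantees on the gain from trade weaken either the incentives or the budget constraint.

In this paper we show that size alone suffices. Consider any market with $n$ agents, independent values in $[0,1]$, and maximum matching of size $k$. First, we give a deterministic mechanism with all three properties whose expected gain from trade is within $O(\sqrt k\log^3 n)$ of the Bayesian second best. It can be learned from samples in polynomial time and made strongly budget balanced. Second, we prove that a loss of $\Omega(\sqrt k)$ is unavoidable. Finally, we show that the loss becomes linear under general downward-closed constraints. Our mechanism brings global budget balance from online bilateral trade to a one-shot market: a few marked-up trades earn a reserve that insures all the others.

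## 1 Introduction

Two-sided markets bring together sellers, who each own an item, and buyers, who each want one. On most platforms only some pairs can trade, and the intermediary must choose a matching and payments without knowing the agents' values. Its goal is to maximize the *gain from trade*, the total value of the matched buyers minus the total cost of the matched sellers. It would like truthful reporting to be a dominant strategy (*DSIC*), nobody to regret taking part (*individual rationality*), and the payments never to leave it with a loss (*budget balance*).

To see the tension, consider $k$ disjoint buyer–seller pairs with values uniform on $[0,1]$. Trading whenever the value exceeds the cost by $1/4$ yields expected gain $9k/64$. With threshold payments this rule is DSIC and breaks even on average, but it loses money on every pair whose gain exceeds $1/2$. Posting the price $1/2$ never loses money, but yields only $k/8$.

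Myerson and Satterthwaite (1983) showed that the efficient outcome, or *first best* (FB), is out of reach even if all three requirements hold only in expectation. The optimum under these weak requirements is the *second best* (SB). Work on general matching markets has approximated these benchmarks by keeping some requirement weak. The DSIC mechanisms of Brustle et al. (2017), Babaioff et al. (2026b) and Bei et al. (2026b) balance the budget only in expectation. The mechanisms of Babaioff et al. (2018) and Bei et al. (2026a) never run a deficit, but are only Bayesian incentive compatible (BIC).

Much less is known when all requirements hold ex post. For a single pair one is essentially left with posted prices (Hagerty and Rogerson, 1987), and even randomized mechanisms that burn money obtain no constant fraction of the first best (Babaioff et al., 2026a). On the complete graph, the trade reduction mechanism of McAfee (1992) loses only one trade. Dütting et al. (2017) handle constraints on each side separately and, as Babaioff et al. (2018) record, leave open the case of constraints across the two sides. The latter paper extends trade reduction to graphs whose agents form large classes with identical neighborhoods. Its guarantee is vacuous on a cycle, a grid or a sparse random graph, however large. This leaves the following question:

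> *Can a dominant-strategy mechanism that never runs a deficit approach the second best in every large matching market, however thin?*

We show that it can, and we determine the rate up to logarithmic factors. Our starting point is the *global budget balance* of Bernasconi et al. (2024) for repeated bilateral trade. Their learner first earns a budget with a multiplicative grid of markups, at little cost in gain from trade, and then spends it on prices that lose money. We pool the budget across the trades of one market rather than across time.

| | Graph | Incentives | No deficit | Gain from trade |
|---|---|---|---|---|
| McAfee (1992) | complete | DSIC | ex post | $\mathrm{FB}-1$ |
| Babaioff et al. (2018) | large classes | DSIC | ex post | $(1-d/q)\,\mathrm{FB}$ |
| Babaioff et al. (2018) | any | BIC | ex post | $\mathrm{SB}/4$ |
| Bei et al. (2026a) | any | BIC | ex post | $\mathrm{FB}/2$ |
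| Brustle et al. (2017) | any | DSIC | ex ante | $\mathrm{SB}/2$ |
| Bei et al. (2026b) | any | DSIC | ex ante | $\mathrm{FB}/e$ |
| **This paper** | **any** | **DSIC** | **ex post** | $\mathrm{SB}-\tilde O(\sqrt k)$, tight |

*Table 1: Guarantees for matching markets. In the second row, $d$ bounds the number of classes adjacent to a class, and $q$ is the least positive number of efficient traders in a class. The first two rows need no prior.*

### 1.1 Overview of Our Results

We call a mechanism *ex-post* if it is deterministic, DSIC, individually rational on every profile, and free of deficit on every profile. For independent values in $[0,1]$ we prove the following.

- Every matching market has an ex-post mechanism with expected gain from trade $\mathrm{SB}-O(\sqrt k\log^3 n)$. From $N+1$ samples per agent, with $N\le n$, we compute in polynomial time one that loses $O(\sqrt{nk/N}\log^3 n)$ in expectation (Theorem 5.3). Its incentive and budget properties hold whatever the samples are.
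- The mechanism can be made strongly budget balanced. It obtains half of the first best up to the same additive term (Corollary 5.4).
- A loss of $\Omega(\sqrt k)$ is necessary, even for randomized mechanisms (Theorem 5.5).
- Under general downward-closed constraints, ex-post mechanisms may obtain only a $35/36+o(1)$ fraction of the second best (Theorem 6.1).

With independent types, Bayesian and dominant-strategy implementation are equivalent when ex-post budget balance is not required (Gershkov et al., 2013). For BIC mechanisms, ex-ante and ex-post budget balance are equivalent too (Börgers and Norman, 2009). Babaioff et al. (2026a) point out that no such reduction is known for DSIC mechanisms. Our results show that in large matching markets both strengthenings can be had at once, at a vanishing cost per trade. The guarantee is additive, so it is informative when $\mathrm{SB}\gg\sqrt k\log^3 n$ and says nothing about small markets.

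### 1.2 Challenges and Techniques

**There is no past.** An online learner looks at its balance and stops spending when it runs out. In a connected market every report may affect every price. A rule such as "cancel everything if there is a deficit" is not truthful, since an agent may avert the cancellation by shading her report. Splitting the market into batches destroys the edges of a thin graph.

**A test that ignores its own trade.** We decide on each trade using the profile in which its two members make their most eager reports. This is truthful, but different trades now see different balances. Each price is determined by one other agent, so the *total* discrepancy between these views is $O(k)$. We design a test that converts this bound into a worst-case guarantee with a reserve of $\tilde O(\sqrt k)$.

**Earning the reserve.** A random subset of the trades is offered prices from a multiplicative grid of markups and quantiles. These offers turn a $1/O(\log^2 n)$ fraction of the gain into profit. The same fact bounds the Lagrange multiplier of the budget constraint, so we need no assumption on the priors beyond independence and boundedness.

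**Concentration of profit.** One report can move every price, so profit does not have bounded differences. However, conditionally on the agents who end up without an item, the winning buyers are independent, and a dual statement holds for sellers. This lets us compare profit with a virtual surplus, which does concentrate.

### 1.3 Further Related Works

**Gain from trade.** The second best is at least half of the first best, and this is tight (Liu et al., 2026a, for bilateral trade; Bei et al., 2026a, and Liu et al., 2026b, for matching markets). Our weights are the Lagrangian virtual values of Myerson and Satterthwaite (1983), ironed as in Myerson (1981). The idea of filtering the edges of an optimal matching appears in Babaioff et al. (2018) and Bei et al. (2026a). Dyadic quantiles were used for posted prices by Colini-Baldeschi et al. (2017).

**From ex-ante to ex-post budgets.** Athey and Miller (2007) use a budget account in repeated trade. Balkanski and Hartline (2016) meet a hard procurement budget in large markets through sequential posted prices, and Hajiaghayi et al. (2026) adapt that approach to event curation. These arguments rely on a sequential order or on prices that do not depend on other reports.

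**Learning from samples.** Shi et al. (2026) study the sample complexity of the second best for one buyer and one seller. Babaioff et al. (2024) learn optimal strongly balanced ex-post mechanisms for one seller and two buyers, and ask about larger markets and richer classes. We address the large-market regime of that question. Our use of empirical virtual values follows work on revenue maximization, e.g., Guo et al. (2019).

## 2 Matching Markets

**The market.** There are $n$ agents, split into buyers $B$ and sellers $S$, and a bipartite graph whose maximum matching has size $k\ge1$. We use signed types. A buyer's type $\theta_i\in I_i=[0,1]$ is her value, and a seller's type $\theta_j\in I_j=[-1,0]$ is minus her cost. A higher type is thus always more eager to trade. Types are independent, and $Q_i(t)=\Pr(\theta_i\ge t)$.

**Mechanisms.** A mechanism maps reports to a matching and payments $p_i$, which are negative when money is received. Let $x_i$ indicate that $i$ is matched. Her utility is $\theta_ix_i-p_i$, the gain from trade is $\mathrm{GFT}=\sum_i\theta_ix_i$, and the profit is $\sum_ip_i$.

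**Definition 2.1.** A deterministic mechanism is *ex-post* if, at every profile, no agent gains by misreporting, all truthful utilities are nonnegative, and the profit is nonnegative. It is *strongly balanced* if the profit is always zero.

**The benchmarks.** FB is the expected maximum gain from trade over all matchings. SB is the supremum of $\mathbb E[\mathrm{GFT}]$ over randomized mechanisms that are BIC, interim individually rational, and have nonnegative expected profit.

**Samples.** Fix $1\le N\le n$. The designer knows the graph and sees $N$ independent profiles, plus one more, $\theta'$, used for tuning. Let $\hat Q_i$ be the empirical version of $Q_i$ on the first $N$ profiles. Put $L=\lceil\log_2n\rceil$ and $\eta=cL/N$. We call the samples *good* if
$$|\hat Q_i(t)-Q_i(t)|\le\sqrt{\eta Q_i(t)}+\eta\qquad\text{for all } i,t.\tag{1}$$
For a suitable absolute constant $c$, this holds with probability at least $1-1/n$, by Bernstein's inequality at the quantiles $1/N,2/N,\dots$ and a union bound.

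**Conventions.** We set
$$\Gamma=10(L+1)^2,\qquad \sigma=C\,L\sqrt{nk/N}.$$
Here $C$ is an absolute constant, large enough that $\sigma$ exceeds each error term of order $\sqrt k\,L+\sqrt{\eta nk}$ that appears below. None of these terms depends on $C$. "With high probability" (w.h.p.) means with probability $1-O(n^{-3})$. Until the proof of Theorem 5.3, probabilistic statements are conditional on good samples. We often use that trade probabilities sum to at most $2k$, so that
$$\textstyle\sum_i\sqrt{\mathbb E[x_i]}\le\sqrt{2nk}.\tag{2}$$

## 3 Weights, Markups and the Two-Phase Mechanism

Section 3.1 builds a base mechanism that nearly maximizes a combination of gain from trade and profit. Section 3.2 converts part of its gain into profit that carries no risk. Section 3.3 combines the two.

### 3.1 Lagrangian Weights for Gain from Trade

Each agent gets a multiplier $\beta_i\in[0,1)$. We always assume that all multipliers lie in $[\beta-1/n,\beta]$, where $\beta=\max_i\beta_i$. The following lemma is proved in Appendix A.1.

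**Lemma 3.1.** *From the samples one can compute a nondecreasing, right-continuous step function $w_i:I_i\to[-2,1]$ with $w_i(\theta)\le\theta$. Call the left end of a step with value above $-2$ a* breakpoint, *and let*
$$\mathrm{gap}_i(t)=\mathbb E\big[\big((1-\beta_i)\theta_i+\beta_it-w_i(\theta_i)\big)\,\mathbb I\{\theta_i\ge t\}\big].$$
*If the samples are good, then $\mathrm{gap}_i(t)\le14\sqrt{\eta Q_i(t)}$ for every $t\in I_i$, and $|\mathrm{gap}_i(t)|\le14\sqrt{\eta Q_i(t)}$ for every breakpoint $t$.*

**The base mechanism.** Let $W$ be the vertex set of a matching. Its *holders* $H=(W\cap B)\cup(S\setminus W)$ are the agents who end up with an item. The holder sets are the bases of a transversal matroid, in which each item can go to its seller or to one of her neighbors.

Give buyer $i$ the score $w_i(\theta_i)$ and seller $j$ the score $-w_j(\theta_j)$. Rank agents by score, breaking ties by index, and let $H$ be the greedy basis. The corresponding set $W=W(\theta)$ of *winners* maximizes $\sum_{i\in W}w_i(\theta_i)$. The *trades* are the edges of a perfect matching on $W$, chosen as a function of the set $W$ alone.

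Call $(i,i')$ an *exchange* if $i\in H$, $i'\notin H$ and $H-i+i'$ is a basis. We use two standard facts about matroids (see Schrijver, 2003).

- **(M1)** A basis is greedy if and only if $i$ outranks $i'$ in each of its exchanges $(i,i')$.
- **(M2)** Moving one element in the ranking changes the greedy basis by at most one exchange, which involves that element.

The buyer and seller of a trade form an exchange, so every winner has an exchange partner. The *witness* of a winning buyer is her highest-ranked exchange partner. The witness of a winning seller is her lowest-ranked one.

In the base mechanism each winner pays her *threshold* $t_i$, the smallest report with which she wins. For a trade $e=(i,j)$, define its gain, profit and *load* by
$$g_e=\theta_i+\theta_j,\qquad \pi_e=t_i+t_j\in[-1,1],\qquad c_e=\#\{\text{winners whose witness is in }e\}.$$
Note that $\sum_ec_e\le2k$. Write $G=\sum_eg_e$ and $\Pi=\sum_e\pi_e$. Let $\theta^e$ be the profile $\theta$ with both members of $e$ raised to the top of their intervals.

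**Lemma 3.2.** *For any samples, the following hold.*

*(a) Every trade has $g_e\in[0,1]$, and every winner has $w_i(\theta_i)\in I_i$.*

*(b) Fix $\theta_{-i}$. The winning reports of $i$ are either none or an interval $[t_i,\max I_i]$, with $t_i$ a breakpoint. The set $W$ is the same for all her winning reports, and the same for all her losing reports. These two sets differ in two agents.*

*(c) For every trade $e$ we have $W(\theta^e)=W(\theta)$. Passing from $\theta$ to $\theta^e$ increases no $\pi_f$, and decreases $\sum_f\pi_f$ by at most $c_e(\theta)$. It decreases no load $c_f$ with $f\ne e$, and increases at most $c_e(\theta)$ of them.*

*(d) Let $\mathcal F_B$ be generated by $W$ and the types of the non-holders. Given $\mathcal F_B$, the thresholds of the winning buyers are fixed, and their types are independent, each drawn from its prior conditioned on $\theta_i\ge t_i$. The same holds for the winning sellers given $\mathcal F_S$, generated by $W$ and the types of the holders.*

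*Proof.* (a) Dropping a trade $(i,j)$ is feasible, so $w_i+w_j\ge0$. The claims follow from $w_i\le\theta_i\le1$ and $w_j\le\theta_j\le0$.

(b) Raising a winner's report moves a holder up or a non-holder down, which preserves (M1). So does lowering a loser's report. The outcome depends on $\theta_i$ only through the step function $w_i$, and the weight $-2$ never wins by (a). Hence $t_i$ is a breakpoint. The last claim is (M2).

(c) By (b), $W$ does not change, and so the exchanges do not change either. By (M1), the threshold of a winning buyer is the least report with which she outranks her witness. Her exchange partners are non-holders. The only non-holder whose score changes is the seller of $e$, who moves down. If that seller is not her witness, then her witness and threshold stay the same. Otherwise her threshold falls by an amount in $[0,1]$, and her witness may change. Sellers are symmetric. So only the $c_e(\theta)$ winners with a witness in $e$ are affected, which gives all the claims.

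(d) Fix a basis $H$ and the types outside it. By (M1), the event that $H$ is greedy is an intersection of one condition on the type of each holder. For a buyer this condition is $\theta_i\ge t_i$. Sellers are symmetric. ∎

Part (b) lets us discard trades without harming incentives.

**Lemma 3.3.** *Assign to each trade $e=(i,j)$ floors $r_i,r_j\in\mathbb R\cup\{\infty\}$ that depend only on $W$ and on the reports outside $e$. Execute $e$ if and only if $\theta_i\ge r_i$ and $\theta_j\ge r_j$, and in that case charge $\max\{t_i,r_i\}$ and $\max\{t_j,r_j\}$. Charge all other agents nothing. This mechanism is DSIC and individually rational at every profile.*

*Proof.* Fix $\theta_{-i}$. Over the winning reports of $i$, her partner and both floors are constant. So either she never trades, or she faces the take-it-or-leave-it price $\max\{t_i,r_i\}$. ∎

Part (b) also gives concentration for sums over winners. The proof is in Appendix A.2.

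**Lemma 3.4.** *Let $Z=\sum_{i\in W}h_i(\theta_i)$, where $|h_i(\theta_i)|\le3$ whenever $i$ wins. Then w.h.p. $|Z-\mathbb EZ|=O(\sqrt k\,L)$.*

We can now compare the base mechanism with every Bayesian mechanism.

**Proposition 3.5.** *If a BIC and interim individually rational mechanism has expected gain $G'$ and expected profit $\Pi'$, then*
$$(1-\beta)G'+\beta\Pi'\le(1-\beta)\,\mathbb EG+\beta\,\mathbb E\Pi+\sigma .$$

*Proof.* Let $x'$ be its allocation and $X_i$ the interim trade probability of $i$, which is nondecreasing. For $u\in[0,1]$ let $U_u=\{\theta:X_i(\theta)>u\}$ and $t_u=\inf U_u$. By Myerson's payment identity and individual rationality, the expected payment of $i$ is at most
$$\bar p_i=\int_0^1t_u\Pr(\theta_i\in U_u)\,du,$$
where empty sets contribute zero.

Apply Lemma 3.1 to each $U_u$, taking the limit $t\downarrow t_u$ if $t_u\notin U_u$, and integrate over $u$. By Jensen's inequality, (2), and the optimality of $W$,
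$$\sum_i\big((1-\beta_i)\mathbb E[\theta_ix'_i]+\beta_i\bar p_i\big)\le\mathbb E\sum_{i\in W}w_i(\theta_i)+14\sqrt{2\eta nk}.$$
In the base mechanism, thresholds are breakpoints. Conditioning on $\theta_{-i}$ and using the lower bound on $\mathrm{gap}_i$ gives
$$\mathbb E\sum_{i\in W}w_i(\theta_i)\le\sum_i\big((1-\beta_i)\mathbb E[\theta_ix_i]+\beta_i\mathbb E[t_ix_i]\big)+14\sqrt{2\eta nk}.$$
Replacing every $\beta_i$ by $\beta$ changes each of the two outer sums by at most $4k/n\le2$. Since $\Pi'\le\sum_i\bar p_i$, the claim follows. ∎

### 3.2 Multiplicative Grid for Profit

For a buyer $i$ and $a\in\{0,\dots,L\}$, let $v_{i,a}$ be her largest sample value $z$ with $\hat Q_i(z)\ge2^{-a}$. Each buyer independently draws $(a,b)$ uniformly from $\{0,\dots,L\}^2$. The *offer* to a trade $e=(i,j)$ consists of the floors
$$r_i=v_{i,a},\qquad r_j=2^{-b}-v_{i,a}.$$
Let $\delta_e=2^{-b}$ if both members meet their floors, and $\delta_e=0$ otherwise. An accepted offer earns profit at least $r_i+r_j=\delta_e$.

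The next result is our counterpart of the multiplicative discretization of Bernasconi et al. (2024).

**Proposition 3.6.** *Let $A=\sum_e\mathbb E[\delta_e\mid\mathcal F_B]$. Then $\Gamma\,\mathbb EA\ge\mathbb EG-\sigma$, and w.h.p. $\Gamma A\ge\mathbb EG-\sigma$.*

*Proof.* Call buyer $i$ *rare* if $Q_i(\theta_i)<16\eta$. Condition on $\mathcal F_B$ and fix a trade $e=(i,j)$ and an index $b$. The event $g_e\ge2^{-b}$ is the event $\theta_i\ge\tau$, for the constant $\tau=\max\{t_i,2^{-b}-\theta_j\}$. Let $q=Q_i(\tau)$. If $q<16\eta$, this event implies that $i$ is rare.

Otherwise (1) gives $\hat Q_i(\tau)\ge q/2>0$, and so $\hat Q_i(\tau)\ge1/N\ge2^{-L}$. Take the least $a$ with $2^{-a}\le\hat Q_i(\tau)$. Then $v_{i,a}\ge\tau$ and $\hat Q_i(v_{i,a})\ge q/4$. Since (1) implies $\hat Q_i\le\frac32(Q_i+\eta)$, we get
$$Q_i(v_{i,a})\ge q/6-q/16\ge q/10.$$
The seller accepts the offer $(a,b)$, because $v_{i,a}\ge\tau$. Hence, in both cases,
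$$\Pr(g_e\ge2^{-b},\ i\text{ not rare}\mid\mathcal F_B)\le10\sum_a\Pr\big(\text{offer }(a,b)\text{ would be accepted}\mid\mathcal F_B\big).$$

Multiply by $2^{-b}$, sum over $b$ and $e$, and use $g_e\le2^{-L}+\sum_b2^{-b}\,\mathbb I\{g_e\ge2^{-b}\}$. This gives
$$\Gamma A\ge\mathbb E[\tilde G\mid\mathcal F_B]-1,\qquad\text{where }\tilde G=G-\#\{\text{rare winning buyers}\}.$$
A buyer is rare with probability at most $16\eta$. So the expected number of rare winners is at most $\sum_i\min\{\mathbb Ex_i,16\eta\}\le4\sqrt{2\eta nk}$, by (2). This proves the first claim.

For the second, Lemma 3.2(d) and Hoeffding's inequality give $\mathbb E[\tilde G\mid\mathcal F_B]\ge\tilde G-O(\sqrt{kL})$ w.h.p. Lemma 3.4 gives $\tilde G\ge\mathbb E\tilde G-O(\sqrt k\,L)$ w.h.p. ∎

### 3.3 Our Two-Phase Mechanism: Earn-and-Spend

The mechanism takes the weights and a probability $\alpha$ as input. Let $m=\lceil\sqrt k\rceil$. Before reports are made, each buyer independently draws her offer and a *label*. The label is $0$ with probability $\alpha$, and otherwise uniform in $\{1,\dots,m\}$. A trade $e$ inherits the label $\xi_e$ of its buyer.

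For $s\in\{1,\dots,m\}$ define
$$P_s(\theta)=\sum_{f:\,1\le\xi_f\le s}\pi_f(\theta),\qquad R_s(\theta)=\#\{f:\ 1\le\xi_f\le s\le\xi_f+c_f(\theta)\},$$
$$\Phi_s(\theta)=\max_{1\le s'\le s}\big(R_{s'}(\theta)-P_{s'}(\theta)\big).$$
Here $P_s$ is the profit of the first $s$ blocks if all their trades are executed. The term $R_s$ sets aside one unit of money for each of these trades whose load is large enough to put its execution in doubt.

> **Earn-and-Spend**
>
> 1. Compute the trades of the base mechanism at the reported profile $\theta$.
> 2. **Phase I.** Execute each trade with label $0$ if it accepts its offer, with the payments of Lemma 3.3. Set the reserve to $\rho=\sum_{e:\,\xi_e=0}\delta_e$.
> 3. **Phase II.** Execute each trade $e$ with $\xi_e\ge1$, at its thresholds, if and only if
> $$\Phi_{\xi_e}(\theta^e)+2\xi_e\le\rho.\tag{3}$$

## 4 Incentives and Budget Balance

The results of this section are deterministic and use no assumption on the priors or the samples. We first bound how much the view of a trade differs from the truth.

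**Lemma 4.1.** *Every trade $e$ with $\xi_e\ge1$ satisfies*
$$\Phi_{\xi_e}(\theta)\le\Phi_{\xi_e}(\theta^e)\le\Phi_{\xi_e}(\theta)+2c_e(\theta).$$

*Proof.* Fix $s\le\xi_e$ and pass from $\theta$ to $\theta^e$. By Lemma 3.2(c), $P_s$ falls by an amount in $[0,c_e(\theta)]$. The trade $e$ is counted in $R_s$ exactly when $s=\xi_e$, whatever its load. No other trade leaves the count, and at most $c_e(\theta)$ join it. Now take the maximum over $s$. ∎

**Theorem 4.2.** *For all samples, multipliers and coins, Earn-and-Spend is an ex-post mechanism.*

*Proof.* The floors of an offer depend only on $W$ and the coins. For a Phase II trade $e$, neither $\theta^e$ nor $\rho$ depends on the reports of its members, once $W$ is given. So test (3) amounts to floors that are either vacuous or infinite. Lemma 3.3 gives DSIC and individual rationality.

Phase I earns at least $\rho\ge0$, so we may assume that some Phase II trade is executed. Let $s$ be the largest label of such a trade. By (3) and Lemma 4.1,
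$$\Phi_s(\theta)\le\rho-2s.$$
Let $f$ be a cancelled trade with $1\le\xi_f\le s$. It fails (3), so Lemma 4.1 gives
$$\rho<\Phi_{\xi_f}(\theta^f)+2\xi_f\le\Phi_s(\theta)+2c_f(\theta)+2\xi_f\le\rho-2s+2c_f(\theta)+2\xi_f .$$
Thus $s<\xi_f+c_f(\theta)$, and $f$ is counted in $R_s(\theta)$. Since every $\pi_f\le1$, the executed Phase II trades earn at least
$$P_s(\theta)-R_s(\theta)\ge-\Phi_s(\theta)\ge2-\rho.\tag{4}$$
Adding Phase I, the total profit is at least $2$. ∎

## 5 Gain from Trade

In Section 5.1 we tune the mechanism and bound its loss. In Section 5.2 we show that the bound is tight up to logarithmic factors.

### 5.1 $\tilde O(\sqrt k)$ Upper Bound

#### 5.1.1 Concentration of Profit

**Lemma 5.1.** *With high probability, $|G-\mathbb EG|\le\sigma$ and $|\beta\Pi-\beta\,\mathbb E\Pi|\le\sigma$.*

*Proof.* The first claim is Lemma 3.4. For the second, define
$$y_i(\theta)=w_i(\theta)-(1-\beta_i)\theta,\qquad\varepsilon_i(\theta)=\min\big\{3,\ 14\sqrt{\eta/Q_i(\theta)}\big\}.$$
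By Lemma 3.2(a), $|y_i|\le1$ on winners. By Lemmas 3.2(d) and 3.1, a winning buyer satisfies
$$\big|\beta_it_i-\mathbb E[y_i(\theta_i)\mid\mathcal F_B]\big|=\frac{|\mathrm{gap}_i(t_i)|}{Q_i(t_i)}\le\varepsilon_i(t_i)\le\varepsilon_i(\theta_i).$$
The same holds for winning sellers with $\mathcal F_S$. Apply Hoeffding's inequality conditionally on $\mathcal F_B$ for the buyers and on $\mathcal F_S$ for the sellers. Since $|\beta\Pi-\sum_{i\in W}\beta_it_i|\le1$, we obtain w.h.p.
$$\Big|\beta\Pi-\sum_{i\in W}y_i(\theta_i)\Big|\le\sum_{i\in W}\varepsilon_i(\theta_i)+O(\sqrt{kL}).$$

Next, $\Pr(Q_i(\theta_i)\le u)\le u$ for all $u$. Therefore
$$\mathbb E[\varepsilon_i(\theta_i)x_i]\le14\int_0^{\mathbb Ex_i}\sqrt{\eta/u}\,du=28\sqrt{\eta\,\mathbb Ex_i},$$
and by (2) these terms sum to $O(\sqrt{\eta nk})$.

Now apply Lemma 3.4 to the sums of the $y_i$ and of the $\varepsilon_i$. It shows that w.h.p. $\beta\Pi$ is within $O(\sqrt k\,L+\sqrt{\eta nk})$ of the constant $\mathbb E\sum_{i\in W}y_i(\theta_i)$. Both quantities are at most $2k$ in absolute value, so the same bound holds for $\beta\,\mathbb E\Pi$. ∎

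#### 5.1.2 Choosing the Multipliers

Let $\bar\beta=1-1/(4\Gamma)$. Start with all multipliers equal to $0$. Cycle through the agents, raising one multiplier at a time by $\bar\beta/n$, until all equal $\bar\beta$. This gives a list of $n^2+1$ base mechanisms, which we call *candidates*.

We select the first candidate with $\beta\,\Pi(\theta')\ge2\sigma$ on the tuning profile. We call $\theta'$ *good* if it satisfies both bounds of Lemma 5.1 for all candidates. By a union bound this has probability $1-O(1/n)$.

**Lemma 5.2.** *Suppose the samples and $\theta'$ are good. If no candidate is selected, then $\mathrm{SB}\le34\Gamma\sigma$. Otherwise the selected candidate has $\mathbb EG\ge\mathrm{SB}-16\Gamma\sigma-2$, and on a fresh profile it has $\Pi\ge0$ w.h.p.*

*Proof.* A candidate that fails the selection test has $\beta\,\mathbb E\Pi<3\sigma$. Apply Proposition 3.5 to the mechanisms in the definition of SB, and use $1-\beta\ge1/(4\Gamma)$. For such a candidate we get
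$$\mathrm{SB}\le\mathbb EG+16\Gamma\sigma.\tag{5}$$

Suppose a candidate is selected. It has $\beta>0$, so it has a predecessor, which satisfies (5). The two differ in the weight of one agent. By (M2), their gains differ by at most $2$ on every profile. Moreover, the selected candidate has $\beta\,\mathbb E\Pi\ge\sigma$, so Lemma 5.1 gives $\Pi\ge0$ w.h.p.

Suppose none is selected, and consider the last candidate, where $\beta=\bar\beta\ge1/2$. Submit *all* of its trades to their offers. By Lemma 3.3 this mechanism is truthful and individually rational. Its gain and profit are nonnegative, and by Proposition 3.6 its expected profit is at least $(\mathbb EG-\sigma)/\Gamma$. Proposition 3.5 then gives
$$\frac{\mathbb EG-\sigma}{2\Gamma}\le\frac{\mathbb EG}{4\Gamma}+4\sigma .$$
Hence $\mathbb EG\le18\Gamma\sigma$, and (5) completes the proof. ∎

#### 5.1.3 Putting Everything Together

**Theorem 5.3.** *Consider any matching market with independent types, and let $1\le N\le n$. There is a polynomial-time algorithm that takes $N+1$ sampled profiles and always outputs a polynomial-time ex-post mechanism, such that*
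$$\mathbb E[\mathrm{GFT}]\ge\mathrm{SB}-O\big(\sqrt{nk/N}\,\log^3n\big).$$
*The expectation is over the samples, the algorithm's coins and the types. In particular, some ex-post mechanism has $\mathbb E[\mathrm{GFT}]\ge\mathrm{SB}-O(\sqrt k\log^3n)$.*

*Proof.* If no candidate is selected, or the selected one has $G(\theta')\le4\Gamma\sigma$, output the mechanism that never trades. Otherwise output Earn-and-Spend with the selected weights and $\alpha=4\Gamma\sigma/G(\theta')$. By Theorem 4.2 the output is ex-post. Every step consists of polynomially many concave envelope and bipartite matching computations.

The gain from trade is never negative and $\mathrm{SB}\le k$. So bad samples or a bad $\theta'$ cost $O(k/n)=O(1)$ in expectation, and we may assume both are good. If the output never trades, Lemma 5.2 gives $\mathrm{SB}=O(\Gamma\sigma)$. It remains to analyze Earn-and-Spend, for which $|G(\theta')-\mathbb EG|\le\sigma$.

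*The cost of Phase I.* The trades with label $0$ have expected total gain $\alpha\,\mathbb EG\le5\Gamma\sigma$.

*The reserve.* By Proposition 3.6, w.h.p. $\Gamma A\ge G(\theta')-2\sigma\ge G(\theta')/2$. In that case $\mathbb E[\rho\mid\mathcal F_B]=\alpha A\ge2\sigma$. Given $\mathcal F_B$, the reserve is a sum of independent variables in $[0,1]$. By the Chernoff bound it is below $\sigma$ with conditional probability at most $e^{-\sigma/4}$. Thus $\rho\ge\sigma$ w.h.p.

*The cost of Phase II.* By Lemma 5.2, w.h.p. $\Pi(\theta)\ge0$. Fix such a profile. Over the random labels,
$$\mathbb E[P_s]=(1-\alpha)\frac sm\,\Pi(\theta)\ge0,\qquad\mathbb E[R_s]\le\sum_f\frac{c_f+1}m\le3\sqrt k .$$
Moreover, $R_s-P_s$ is a sum of at most $k$ independent variables in $[-1,2]$. Hoeffding's inequality and a union bound over $s$ give $\Phi_m(\theta)=O(\sqrt{kL})$ w.h.p.

On these events, Lemma 4.1 shows that every Phase II trade with $c_e\le\sqrt k$ satisfies
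$$\Phi_{\xi_e}(\theta^e)+2\xi_e\le\Phi_m(\theta)+2\sqrt k+2m\le\sigma\le\rho,$$
so it is executed. At most $2\sqrt k$ trades have a larger load, and each has gain at most $1$.

Altogether,
$$\mathbb E[\mathrm{GFT}]\ge\mathbb EG-5\Gamma\sigma-2\sqrt k-O(1)\ge\mathrm{SB}-O(\Gamma\sigma).$$
For the last claim, take $N=n$ and fix samples and coins that do at least as well as the average. ∎

**Corollary 5.4.** *With one more sample, Theorem 5.3 holds for strongly balanced ex-post mechanisms. In particular, every matching market has such a mechanism with $\mathbb E[\mathrm{GFT}]\ge\mathrm{FB}/2-O(\sqrt k\log^3n)$.*

*Proof.* We use the excluded-agent device of Faltings (2004). Fix an agent $o$, replace her report by a sample from her prior, and run the mechanism. Then cancel her trade, if any, and pay her the resulting profit.

Lemma 3.3 still applies to the other agents, and the report of $o$ is ignored. If no Phase II trade passes (3), every executed trade has nonnegative profit. Otherwise, by (4), the markups $\delta_e$ and the Phase II profits sum to at least $2$, and the cancellation removes one term of size at most $1$. In both cases $o$ receives a nonnegative amount. The gain from trade falls by at most $1$.

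The last claim follows from the bound $\mathrm{SB}\ge\mathrm{FB}/2$, which Bei et al. (2026a) prove for every matching market with independent values and costs in $[0,1]$. ∎

### 5.2 $\Omega(\sqrt k)$ Lower Bound

The hard instance has $k$ disjoint pairs, and each agent is either *high* or *low*. Buyers have type $1$ or $1/4$, and sellers have type $0$ or $-3/4$. A pair with zero, one or two low members has gain $1$, $1/4$ or $-1/2$, respectively.

The efficient rule $x^*$ trades when both members report at least their low type and one of them reports her high type. With threshold payments it is DSIC. In the three cases above its profit is $-1/2$, $1/4$ and $0$.

Let $\theta^{(i)}$ be $\theta$ with agent $i$ switched between high and low. A high agent can imitate her low type, so her utility is at least $\frac34x_e(\theta^{(i)})$. Hence the profit that any DSIC and individually rational mechanism collects from these pairs is at most
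$$\Psi_x(\theta)=\sum_e\Big(g_e\,x_e(\theta)-\frac34\sum_{i\in e\text{ high}}x_e(\theta^{(i)})\Big),\tag{6}$$
where $x_e$ is the probability that pair $e$ trades. For $x^*$, this expression equals the profit.

**Theorem 5.5.** *For every $k$ there is a market with $2k$ agents in which every ex-post mechanism has $\mathbb E[\mathrm{GFT}]\le\mathrm{SB}-\sqrt k/136$. This holds even for randomized mechanisms that meet the three requirements, at each profile, only in expectation over their coins.*

*Proof.* Let each agent be high with probability $1/2$. Then $Y=\Psi_{x^*}$ is a sum of $k$ independent terms with mean $0$, variance $3/32$ and fourth moment $9/512$. In particular $x^*$ breaks even in expectation, so $\mathrm{SB}=\mathrm{FB}$. We also have $\mathbb EY^4\le3(\mathbb EY^2)^2$, so Hölder's inequality gives
$$\mathbb E|Y|\ge\frac{(\mathbb EY^2)^{3/2}}{(\mathbb EY^4)^{1/2}}\ge\sqrt{k/32}.$$

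Take any mechanism as in the statement and let $d_e=|x_e-x_e^*|$. By (6), at every profile,
$$0\le\Psi_x(\theta)\le Y(\theta)+\sum_e\Big(d_e(\theta)+\sum_{i\in e}d_e(\theta^{(i)})\Big).$$
Switching an agent preserves the prior. Therefore
$$\tfrac12\,\mathbb E|Y|=\mathbb E\max\{-Y,0\}\le3\,\mathbb E\sum_ed_e .$$
Finally, $|g_e|\ge1/4$ always, so
$$\mathrm{FB}-\mathbb E[\mathrm{GFT}]=\mathbb E\sum_e|g_e|\,d_e\ge\frac{\mathbb E|Y|}{24}\ge\frac{\sqrt k}{136}.\qquad∎$$

## 6 Downward-Closed Constraints

Several of the Bayesian guarantees in Table 1 extend to any downward-closed family of feasible matchings. Our proof uses the exchange structure of graphs, and we show that some such structure is needed. The reason is that the second best can finance one submarket with the profit of another, even if the two never operate together.

**Theorem 6.1.** *Let $\gamma=81/128$. For every $k$ there is a market with downward-closed constraints, $4k$ agents and at most $k$ trades, in which $\mathrm{SB}\ge\frac{36}{35}\gamma k$, while every ex-post mechanism has $\mathbb E[\mathrm{GFT}]\le\gamma k+\sqrt k$.*

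*Proof.* There are two groups of $k$ disjoint pairs, and all trades must lie in the same group. In the first group, buyers have value $\gamma$ and sellers have cost $0$ with certainty. The second group is as in Section 5.2, except that agents are high with probability $3/4$.

On the second group, $x^*$ has expected gain $84/128$ and expected profit $-24/128$ per pair. Run it with probability $81/105$. Otherwise, post the prices $\gamma$ and $0$ to the first group. The expected profit is zero, and the expected gain is $\frac{108}{105}\gamma k=\frac{36}{35}\gamma k$.

Now take an ex-post mechanism, and let $\mathcal E$ be the event that the first group does not trade. From here on, sums range over the second group. On $\mathcal E$, the first group pays at most zero, so (6) gives $\Psi_x\ge0$. Outside $\mathcal E$, all $x_e(\theta)$ vanish. By monotonicity so does $x_e(\theta^{(i)})$ for each high $i\in e$, and thus $\Psi_x=0$.

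Let $\ell_e$ be the number of low members of $e$. A high type is three times as likely as a low one, so
$$0\le\mathbb E\Psi_x=\mathbb E\sum_ex_e\big(g_e-\tfrac94\ell_e\big).$$
Add $1/8$ of this quantity to the expected gain of the second group, and let $T$ count the pairs with $\ell_e=0$. Since $g_e-\ell_e/4\le0$ whenever $\ell_e\ge1$,
$$\mathbb E\sum_ex_eg_e\le\tfrac98\,\mathbb E\sum_ex_e\big(g_e-\tfrac14\ell_e\big)\le\tfrac98\,\mathbb E[T\,\mathbb I_{\mathcal E}]\le\gamma k\Pr(\mathcal E)+\sqrt k .$$
The last step uses $\mathbb ET=9k/16$ and $\mathbb E|T-\mathbb ET|\le\sqrt k/2$. The first group contributes at most $\gamma k\,(1-\Pr(\mathcal E))$, which proves the bound. ∎

## 7 Final Remarks and Open Problems

We have shown that, in matching markets with independent bounded values, dominant strategies and ex-post budget balance together cost $\tilde\Theta(\sqrt k)$ in the worst case relative to the Bayesian second best. No thickness is required. The logarithmic factors and the optimal dependence on the number of samples remain to be determined. It would also be interesting to replace $k$ by SB itself, which would cover markets with many trades of very small gain.

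Theorem 6.1 applies to ex-post mechanisms and hence to lotteries over them. We do not know whether general downward-closed constraints allow a sublinear loss when the budget must balance at every profile, but only in expectation over the mechanism's coins.

## A Appendix

### A.1 Proof of Lemma 3.1

We drop the index $i$ and write $\hat{\mathbb E}$ for the empirical mean.

**Construction.** Let $J(t)=\hat{\mathbb E}[((1-\beta)\theta+\beta t)\,\mathbb I\{\theta\ge t\}]$. Take the upper concave envelope of the origin and the points $(\hat Q(z),J(z))$, where $z$ ranges over the sample values. Let $z_1>\dots>z_r$ be the values at its vertices other than the origin. Put $z_0=\infty$, corresponding to the origin. On $[z_l,z_{l-1})$, let $w$ be the slope of the envelope between $\hat Q(z_{l-1})$ and $\hat Q(z_l)$, or $-2$ if that is larger. Below $z_r$, let $w=-2$. By concavity, $w$ is nondecreasing.

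To see that $w(\theta)\le\theta$, let $z=z_l$. If $z$ is the largest sample value, the slope equals $z$. Otherwise, let $z'$ be the next larger sample value. Its point lies on or below the envelope, so the slope is at most
$$\frac{J(z)-J(z')}{\hat Q(z)-\hat Q(z')}=z-\frac{\beta(z'-z)\hat Q(z')}{\hat Q(z)-\hat Q(z')}\le z .$$

**The empirical gap.** At a sample value $t$, the quantity $\hat{\mathbb E}[w(\theta)\mathbb I\{\theta\ge t\}]$ is at least the height of the envelope at $\hat Q(t)$, and hence at least $J(t)$. Both inequalities are equalities at breakpoints. For any other $t$, raising $t$ to the next sample value can only increase the empirical gap, and if there is no such value the gap is zero. So the empirical gap is always at most zero, and it is zero at breakpoints.

**The true gap.** On $[t,\max I]$, the function $f(\theta)=(1-\beta)\theta+\beta t-w(\theta)$ is right-continuous, is bounded by $3$ in absolute value, and has total variation at most $4$. The difference between the true and empirical gaps equals
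$$f(t)\,(Q-\hat Q)(t)+\int_{(t,\max I]}(Q-\hat Q)\,df .$$
By (1), its absolute value is at most $7(\sqrt{\eta Q(t)}+\eta)$. This is at most $14\sqrt{\eta Q(t)}$ when $Q(t)\ge\eta$. When $Q(t)<\eta$, we have directly $|\mathrm{gap}(t)|\le3Q(t)\le3\sqrt{\eta Q(t)}$. ∎

### A.2 Proof of Lemma 3.4

By Lemma 3.2(b), resampling $\theta_i$ changes $Z$ by at most $6$, and it changes $Z$ only if $i$ wins before or after the resampling. Reveal the types in order, and let $\nu_i=\Pr(i\in W\mid\theta_1,\dots,\theta_{i-1})$. The Doob martingale of $Z$ has increments bounded by $6$. Its $i$-th conditional variance is at most half the conditional mean square of the change under resampling, and so at most $36\nu_i$.

At any stopping time, the conditional expectation of the sum of the remaining $\nu_i$ is the expected number of winners among the remaining agents. This is at most $2k$. By Markov's inequality, that sum exceeds $4k$ with conditional probability at most $1/2$. Since $\nu_i\le1$, we may apply this each time the partial sum first passes a multiple of $4k+1$. We obtain
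$$\Pr\Big(\sum_i\nu_i>3L(4k+1)\Big)\le2^{-3L}\le n^{-3}.$$

Freedman's inequality (1975) states that a martingale with increments bounded by $K$ deviates from its mean by $\lambda$, while having total conditional variance at most $V$, with probability at most $2\exp(-\lambda^2/(2V+2K\lambda/3))$. Taking $K=6$, $V=108L(4k+1)$ and $\lambda$ a large constant multiple of $\sqrt k\,L$ completes the proof. ∎
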